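\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{example}{Example}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\EOL}{\textsc{End-of-Line}}
\newcommand{\UEOL}{\textsc{Unique-End-of-Line}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}

\title{Hardness of Approximation in Games with a Unique Nash Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a game with a unique Nash equilibrium there is no doubt about which equilibrium should be played, but the players still have to find it. Ghosh, Goldberg and Hollender recently proved that doing so with inverse-polynomial error in a bimatrix game is as hard as \UEOL, and asked whether such games admit a polynomial-time approximation scheme. We show that they do not, assuming the exponential time hypothesis for \UEOL. More precisely, there is a constant $\eps>0$ such that finding an $\eps$-Nash equilibrium of a bimatrix game of size $N$ with a unique equilibrium takes time $N^{\log^{1-o(1)}N}$, which essentially matches the algorithm of Lipton, Markakis and Mehta. We also show that every problem with unique solutions that reduces to \EOL{} reduces to \UEOL. This answers a second question of the same authors, on linear arithmetic circuits with a unique fixed point.
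\end{abstract}

\section{Introduction}

Two drivers must each choose a side of the road. They get $1$ if they choose the same side and $0$ otherwise, so their game has three Nash equilibria. Now add a student, who must answer a puzzle that has exactly one correct answer, and give each driver a third action, \emph{Stay home}. The new payoffs are the following.
\begin{itemize}
\item The student gets $0.001$ if her answer is correct, and $0$ otherwise.
\item A driver who stays home gets $2$ if the student is correct, and $-1$ otherwise.
\item A driver who is alone on the road gets $0$.
\end{itemize}
The new game has a unique equilibrium: the student answers correctly and both drivers stay home. If we tolerate a regret of $0.01$, however, the student may answer anything. Whoever writes down such an approximate equilibrium has two options. One is to put substantial probability on the correct answer, which means solving the puzzle. The other is to let the drivers drive, which means approximately solving their original game. Thus the additional actions have removed all the original equilibria, but they offer no shortcut to someone who cannot solve the puzzle.

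We use this effect to determine the complexity of finding approximate equilibria in two-player games that have a unique exact equilibrium. Ghosh, Goldberg and Hollender~\cite{GGH} showed that the exact problem is equivalent to \UEOL, the restriction of the PPAD-complete problem \EOL{} to instances with one solution. Their hardness result extends to inverse-polynomial error. They asked whether the problem has a polynomial-time approximation scheme (PTAS), or whether Rubinstein's lower bound for general games~\cite{Rub} can be extended to it under a suitable assumption~\cite[Open problem 3]{GGH}. We prove that the lower bound extends, with the same exponent, if \UEOL{} takes the place of \EOL{} in the assumption.

Rubinstein's games are built from error-correcting codes and probabilistically checkable proofs, and his analysis says nothing about the number of their exact equilibria. We leave these games unchanged and give them the role of the drivers' game. The work lies in implementing the student. The puzzle has far more possible answers than we can afford actions, we must reward the correct answer without knowing it, and everything has to be simulated by two players without creating a second equilibrium.

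We also ask which problems reduce to \UEOL. We show that every problem with unique, efficiently verifiable solutions that reduces to \EOL{} does. In particular this holds for linear arithmetic circuits with a unique fixed point, which settles~\cite[Open problem 4]{GGH}.

\subsection{Related work}

Our results connect two lines of research. The first concerns \textbf{approximate equilibria}. Computing a Nash equilibrium is complete for the class PPAD of Papadimitriou~\cite{Pap}, as shown by Daskalakis, Goldberg and Papadimitriou~\cite{DGP} and, for two players and inverse-polynomial error, by Chen, Deng and Teng~\cite{CDT}. For constant error, Lipton, Markakis and Mehta~\cite{LMM} gave an algorithm with running time $N^{O(\log N)}$. Hazan and Krauthgamer~\cite{HK} showed that finding an approximate equilibrium of high welfare is as hard as finding a planted clique. Braverman, Ko and Weinstein~\cite{BKW} based the hardness of that problem on the exponential time hypothesis, using the two-prover tests of Aaronson, Impagliazzo and Moshkovitz~\cite{AIM}. Babichenko, Papadimitriou and Rubinstein~\cite{BPR} gave a quasi-polynomial lower bound for finding any approximate equilibrium, assuming a PCP conjecture for PPAD, and Rubinstein~\cite{Rub} obtained it from the exponential time hypothesis for PPAD alone. None of these reductions guarantees a unique equilibrium. We use Rubinstein's reduction as a black box, and our Proposition~\ref{prop:test} is a variant of the constructions in~\cite{AIM,BKW,BPR}. Asking for a solution to either one of two instances is a device of Daskalakis and Papadimitriou~\cite{DP}.

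The second line concerns \textbf{uniqueness and equilibrium selection}. Etessami and Yannakakis~\cite{EY} gave evidence that it is hard to get close to the unique equilibrium of a three-player game. Mehta~\cite{Meh} reduced linear arithmetic circuits with a unique fixed point to symmetric games with a unique symmetric equilibrium. The closest work to ours is~\cite{GGH}, whose hardness theorem we also use as a black box. That paper simulates polymatrix games by bimatrix games without changing the number of equilibria, by means of secondary actions. Our Proposition~\ref{prop:sim} is a simulation of the same kind, built on the matching pennies gadget of~\cite{CDT}. Finally, we detect deviations from a prescribed mixed strategy with bets on sets of actions, priced so that they break even if that strategy is played. Geffner and Tennenholtz~\cite{GT} use these bets to protect a given equilibrium from collusion, and related games on subsets go back to Alth\"ofer~\cite{Alt}.

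\subsection{Paper Structure}

Section~\ref{sec:defs} contains the definitions and the earlier results that we need. We state our results in Section~\ref{sec:results} and explain the ideas behind them in Section~\ref{sec:sketch}. Section~\ref{sec:main} gives the main construction, and Section~\ref{sec:lower} derives the lower bound from it. Section~\ref{sec:unique} deals with general problems with unique solutions. Section~\ref{sec:conclusion} lists some questions that remain open.

\section{Basic definitions}\label{sec:defs}

All numbers given to an algorithm are rational and written in binary. The \emph{size} of a game is the length of its description, and the size of a circuit is its number of inputs and gates. The notation $\tO$ hides polylogarithmic factors. Distances between distributions are total variation distances.

\subsection{Games and Equilibria}

The \emph{regret} of a player at a mixed strategy profile is the payoff of her best reply minus her current payoff. A profile is an \emph{$\eps$-Nash equilibrium} if every regret is at most $\eps$. By \emph{equilibrium} we mean the case $\eps=0$. We will use the following consequence of the definition several times.
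\begin{quote}
$(\ast)$ If a player has regret at most $\rho$ and gives probability $p>0$ to a set of actions, then her strategy conditioned on that set earns within $\rho/p$ of her best reply.
\end{quote}

A \emph{bimatrix game} is a finite two-player game. It is \emph{normalized} if its payoffs lie in $[0,1]$. A \emph{bipartite polymatrix game} has a set $U$ of \emph{row agents} and a set $V$ of \emph{column agents}. If each $v\in V$ plays the mixed strategy $y_v$, then action $a$ of agent $u\in U$ earns
\[
\pi_u(a,y)=\sum_{v\in V}(M^{uv}y_v)_a ,
\]
where the $M^{uv}$ are given matrices. The payoffs of column agents are defined symmetrically. We call the entries of these matrices the \emph{entries} of the game. Since each $y_v$ sums to $1$, every affine function of the strategies on the opposite side can serve as a payoff.

\subsection{Search problems with unique solutions}

A \emph{promise search problem} consists of a polynomial-time decidable, polynomially balanced relation between instances and solutions, together with a set of \emph{promised} instances, each of which has a solution. It has \emph{unique solutions} if each promised instance has exactly one. A \emph{reduction} maps promised instances to promised instances, and maps every solution of the new instance back to a solution of the old one. Both maps run in polynomial time unless we say otherwise.

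An instance of \EOL{} consists of circuits $S,P:\{0,1\}^m\to\{0,1\}^m$ with $P(0)=0\neq S(0)$. Its size is the total size of the circuits. It describes a directed graph that has an edge $u\to v$ if $u\ne v$, $S(u)=v$ and $P(v)=u$. A solution is a vertex $v$ with $P(S(v))\ne v$, or a vertex $v\neq 0$ with $S(P(v))\ne v$. The problem \UEOL{} adds the promise that there is exactly one solution, and UPPAD is the class of promise search problems that reduce to it~\cite{GGH}.

Rubinstein's hypothesis states that \EOL{} takes time $2^{\widetilde\Omega(n)}$ on instances of size $n$. We use the following mild form of its analogue for \UEOL.

\begin{hypothesis}\label{hyp}
For no constant $c>0$ can \UEOL{} be solved in time $O(2^{n^{1-c}})$ on instances of size $n$.
\end{hypothesis}

\subsection{Earlier results}

\begin{fact}[{\cite[Theorem 1.1]{GGH}}]\label{fact:ggh}
Finding the exact equilibrium of a bimatrix game that is promised to have a unique equilibrium is UPPAD-complete.
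\end{fact}

The next fact is the reduction by which Rubinstein proves his lower bound.

\begin{fact}[\cite{Rub}]\label{fact:rub}
There is a constant $\eps_R>0$ such that \EOL{} on instances of size $n$ reduces, in time $2^{n^{1/2+o(1)}}$, to finding an $\eps_R$-Nash equilibrium of a normalized bimatrix game.
\end{fact}

\begin{fact}[Quasi-linear PCP theorem~\cite{BS,Din}]\label{fact:pcp}
There are constants $d\in\mathbb N$ and $\gamma\in(0,1)$, a finite alphabet $\Sigma$, and a polynomial-time algorithm that turns a Boolean circuit $\Phi$ of size $n$ into $L=\tO(n)$ constraints over $\Sigma$. Each constraint involves at most two variables, and each variable occurs in at least one and at most $d$ constraints. Moreover, in polynomial time,
\begin{itemize}
\item[(a)] an input accepted by $\Phi$ can be turned into an assignment that satisfies all constraints;
\item[(b)] an assignment that violates at most $\gamma L$ constraints can be turned into an input accepted by $\Phi$.
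\end{itemize}
\end{fact}

This standard witness-preserving form is obtained by applying the quasi-linear assignment tester of~\cite{Din} to the circuit that accepts the encodings, under Spielman's code~\cite{Spi}, of the inputs accepted by $\Phi$, and then applying the degree reduction of~\cite{Din}.

\section{Main Results}\label{sec:results}

Our first theorem is the lower bound.

\begin{theorem}\label{thm:lower}
There is a constant $\eps>0$ with the following property. Consider the problem of finding an $\eps$-Nash equilibrium of a normalized bimatrix game of size $N$ that is promised to have a unique equilibrium. Then:
\begin{itemize}
\item[(a)] \UEOL{} on instances of size $n$ reduces to this problem in time $2^{n^{1/2+o(1)}}$.
\item[(b)] Under Hypothesis~\ref{hyp}, for no constant $c>0$ can this problem be solved in time $N^{O(\log^{1-c}N)}$.
\end{itemize}
\end{theorem}

Part (a) is unconditional. It rules out a PTAS unless \UEOL{} can be solved in time $2^{n^{1/2+o(1)}}$. The exponent in part (b) is optimal by~\cite{LMM}. Some hardness assumption on \UEOL{} is unavoidable: by Fact~\ref{fact:ggh}, a polynomial-time algorithm for it would find even the exact equilibrium.

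Theorem~\ref{thm:lower} follows from a general transformation, which does for an arbitrary game what the student does for the drivers.

\begin{theorem}\label{thm:embed}
There are constants $\eps_0,c_0>0$ with the following property. Let $\Gamma$ be a normalized bimatrix game and $\Phi$ a Boolean circuit of size $n$. Let $I$ be an instance of \UEOL{} with solution $s$, and let $D$ be a circuit such that $\Phi$ accepts $D(s)$. Given $\Gamma,\Phi,I$ and $D$, one can construct in time $\mathrm{poly}(|\Gamma|,|I|,|D|)\cdot 2^{\tO(\sqrt n)}$ a normalized bimatrix game $\Gamma^*$ such that:
\begin{itemize}
\item[(a)] $\Gamma^*$ has a unique equilibrium.
\item[(b)] For $\eps\le\eps_0$, every $\eps$-Nash equilibrium of $\Gamma^*$ can be turned into either an input accepted by $\Phi$ or a $c_0\eps$-Nash equilibrium of $\Gamma$.
\end{itemize}
The conversion in (b) takes time polynomial in the construction time and the length of the given profile.
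\end{theorem}

Nothing is assumed about the equilibria of $\Gamma$, and $\Gamma$ need not be related to $I$. Our last theorem describes the class UPPAD.

\begin{theorem}\label{thm:unique}
If a promise search problem has unique solutions and reduces to \EOL, then it reduces to \UEOL.
\end{theorem}

A \emph{linear arithmetic circuit} has rational constants and gates for addition, multiplication by a rational constant, maximum and minimum.

\begin{corollary}\label{cor:fixp}
Finding the fixed point of a linear arithmetic circuit that maps $[0,1]^m$ to itself and is promised to have a unique fixed point is UPPAD-complete.
\end{corollary}

\section{Sketch of the Proofs}\label{sec:sketch}

In Theorem~\ref{thm:embed}, the puzzle is to find an input accepted by $\Phi$. We cannot give the student one action per input. We replace her by two \emph{provers}, each of whom names a piece of a probabilistically checkable proof (a \emph{question}) and states its contents (an \emph{answer}). There are $\tO(\sqrt n)$ pieces, each of length $\tO(\sqrt n)$. If both provers choose their questions almost uniformly and their answers rarely disagree, then an accepted input can be read off their strategies.

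To reward the correct answers, we let two further agents play a game whose unique equilibrium spells out the proof derived from $D(s)$. One prover is paid for agreeing with them, and the other for agreeing with the first. The first payment is tiny, and in an approximate equilibrium it means nothing. It is only needed in exact equilibria.

It remains to control the questions. The usual method is to make the prover hide from an opponent who picks a set of questions. This creates many equilibria.

\begin{example}
A prover picks one of the questions $1,2,3,4$. Her opponent picks two questions, and wins one unit from her if hers is among them. In equilibrium the prover chooses uniformly. The opponent may mix equally between $\{1,2\}$ and $\{3,4\}$, or between $\{1,3\}$ and $\{2,4\}$, or use any convex combination of these two strategies.
\end{example}

If the opponent picks a single question, then the equilibrium is unique. But then the incentives are too weak for approximate equilibria.

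\begin{example}
There are $h$ questions and the opponent picks one of them uniformly at random. A prover who mixes uniformly over only $\sqrt h$ questions has regret $0$, and her opponent has regret less than $1/\sqrt h$.
\end{example}

We use both kinds of opponent, for different purposes. \emph{Seekers} pick single questions, and they make the questions exactly uniform in exact equilibria. \emph{Auditors} may bet on sets of questions at fair odds, but they receive a small fee for not betting, so in exact equilibria they never bet. The bets do not affect the provers' payoffs. Their effect is to make staying out of $\Gamma$ unattractive for its two players. So we never force the provers to behave in an approximate equilibrium. If they do not, the auditors bet, and the profile contains an approximate equilibrium of $\Gamma$.

For Theorem~\ref{thm:unique}, we follow each line of the \EOL{} instance to its end, write down the solution found there, and walk back. Since all ends give the same solution, every line except the one that starts at $0$ can be closed into a cycle.

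\section{Proof of Theorem~\ref{thm:embed}}\label{sec:main}

\subsection{Construction of $\Gamma^*$}

The construction uses three propositions, which we prove in Section~\ref{sec:technical}. The first lets two players simulate many agents.

\begin{proposition}\label{prop:sim}
Let $\Pi$ be a bipartite polymatrix game with $k$ agents on each side and entries in $[-1,1]$. One can construct in polynomial time a bimatrix game $B(\Pi)$ with payoffs in $[-2,2]$ such that:
\begin{itemize}
\item[(a)] If $\Pi$ has a unique equilibrium $(x,y)$, then $B(\Pi)$ has a unique equilibrium. For each row agent $u$ and each action $a$ of $u$, the row player has an action $(u,a)$, which she plays in this equilibrium with probability $\lambda x_u(a)$. Here $\lambda>0$ does not depend on $u$ or $a$.
\item[(b)] For $\eps\le 1/(48k^2)$, every $\eps$-Nash equilibrium of $B(\Pi)$ can be turned in polynomial time into a $960k^4\eps$-Nash equilibrium of $\Pi$.
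\end{itemize}
\end{proposition}

The second gives a game whose equilibrium displays any prescribed function of the solution of $I$.

\begin{proposition}\label{prop:display}
Let $I$ be an instance of \UEOL{} with solution $s$, and let $E$ be a circuit with output bits $E_1,\dots,E_r$. One can construct in time $\mathrm{poly}(|I|,|E|)$ a bimatrix game with payoffs in $[-2,2]$, with distinguished row actions $e_1,\dots,e_r$, that has a unique equilibrium. In this equilibrium $e_t$ has probability $\lambda E_t(s)$, where $\lambda>0$ does not depend on $t$.
\end{proposition}

The third is the test taken by the provers.

\begin{proposition}\label{prop:test}
There is a constant $\delta\in(0,1)$ such that, given a satisfiable circuit $\Phi$ of size $n$, one can list the following in time $2^{\tO(\sqrt n)}$: sets $Q,Q'$ of $\tO(\sqrt n)$ questions, a set $X$ of question--answer pairs $(i,a)$ with $i\in Q$, a set $Y$ of pairs $(j,b)$ with $j\in Q'$, and a function $W:X\times Y\to\{0,1\}$. They have these properties.
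\begin{itemize}
\item[(a)] From an input accepted by $\Phi$ one can compute in time $\mathrm{poly}(n)$ answers $a^*_i$ and $b^*_j$ to all questions such that, for every $(i,a)\in X$,
\[
W\big((i,a),(j,b^*_j)\big)=1\text{ for all }j\in Q'\quad\Longleftrightarrow\quad a=a^*_i .
\]
\item[(b)] Let $x$ and $y$ be distributions on $X$ and $Y$ whose marginals on $Q$ and $Q'$ are within $\delta$ of uniform, and suppose that $\mathbb E_{x\otimes y}W\ge 1-\delta$. Then an input accepted by $\Phi$ can be computed in time polynomial in $n$, $|X|$, $|Y|$ and the lengths of $x$ and $y$.
\end{itemize}
\end{proposition}

Fix $\Gamma,\Phi,I,D$ as in Theorem~\ref{thm:embed}, and apply Proposition~\ref{prop:test} to $\Phi$. Let $a^*_i$ and $b^*_j$ be the answers computed from $D(s)$. We do not know them, but we can build a circuit $E$ that, on input $s$, outputs for each $(j,b)\in Y$ a bit indicating whether $b=b^*_j$. Let $\Gamma_0$ be the game that Proposition~\ref{prop:display} gives for $I$ and $E$, and let $e_{j,b}$ be its distinguished actions.

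We define a bipartite polymatrix game $\Pi$ with row agents $F,T,K,A,G$ and column agents $F',T',K',A',G'$. Write $f,x,y,\kappa,\kappa'$ for the strategies of $F,T,T',K,K'$, respectively.

\begin{itemize}
\item \textbf{Solvers.} Agents $F$ and $F'$ play $\Gamma_0$ and receive nothing else.

\item \textbf{Provers.} The actions of $T'$ are the pairs $(j,b)\in Y$, with payoff
\[
f(e_{j,b})-\kappa(j).
\]
The actions of $T$ are the pairs $(i,a)\in X$, with payoff
\[
\mathbb E_{(j,b)\sim y}\,W\big((i,a),(j,b)\big)-\tfrac{\delta}{4}\,\kappa'(i),
\]
and an action $\bot$ with payoff $1-\delta/2$. Let $\bar x$ and $\bar y$ be the distributions that $x$ and $y$ induce on $Q\cup\{\bot\}$ and on $Q'$.

\item \textbf{Seekers.} Agent $K$ picks $j\in Q'$ and gets $\bar y(j)$. Agent $K'$ picks $i\in Q$ and gets $\bar x(i)$.

\item \textbf{Auditors.} Both $A$ and $A'$ have an action \emph{Pass}, with payoff $\delta/4$. Let $\alpha$ and $\alpha'$ be the probabilities with which they play it. Agent $A$ may instead bet on a set $J\subseteq Q'$, and agent $A'$ on a set $J\subseteq Q\cup\{\bot\}$. These bets pay, respectively,
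\[
\bar y(J)-\frac{|J|}{|Q'|}\qquad\text{and}\qquad \bar x(J)-\frac{|J\cap Q|}{|Q|}.
\]
Agent $A'$ also has an action \emph{Follow}, with payoff $1-\alpha$.

\item \textbf{Original players.} Agents $G$ and $G'$ have the actions of the two players of $\Gamma$. Such an action earns its payoff in $\Gamma$ if the other agent also plays an action of $\Gamma$, and $0$ otherwise. Each also has an action \emph{Exit}, played with probabilities $\tau$ and $\tau'$. It pays $3\alpha'-1$ to $G$ and $3\tau-1$ to $G'$.
\end{itemize}

Every payoff is an affine function of strategies on the opposite side, and all entries can be taken in $[-2,2]$. Let $\Pi/2$ be the game with all entries halved. We define $\Gamma^*$ to be $B(\Pi/2)$, normalized by the map $z\mapsto(z+2)/4$. The auditors have $2^{\tO(\sqrt n)}$ actions, so the construction takes the time claimed.

\subsection{Proof of Correctness}

\subsubsection{Part (a)}

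By Proposition~\ref{prop:sim}(a) and Nash's existence theorem, it suffices to show that $\Pi$ has at most one equilibrium. Take any equilibrium of $\Pi$. We determine its strategies one after another.

The solvers play the unique equilibrium of $\Gamma_0$. Hence $f(e_{j,b})$ equals $\lambda>0$ if $b=b^*_j$, and $0$ otherwise. For $T'$, an action $(j,b)$ with $b\ne b^*_j$ is therefore strictly worse than $(j,b^*_j)$, which earns $\lambda-\kappa(j)$. Since $K$ and $T'$ play best replies,
\[
\max_j\bar y(j)=\sum_j \bar y(j)\kappa(j)=\min_j\kappa(j).
\]
The left side is at least $1/|Q'|$ and the right side is at most $1/|Q'|$. So $\bar y$ and $\kappa$ are both uniform, and $y$ is uniform on the pairs $(j,b_j^*)$.

By Proposition~\ref{prop:test}(a), action $(i,a^*_i)$ of $T$ now earns $1-\frac\delta4\kappa'(i)$. This is strictly more than $\bot$ earns, and strictly more than any $(i,a)$ with $a\neq a_i^*$ earns. The same argument as above shows that $\kappa'$ is uniform and that $x$ is uniform on the pairs $(i,a^*_i)$.

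All bets now earn $0$, so $\alpha=1$. Then \emph{Follow} earns $0$, so $\alpha'=1$. Hence \emph{Exit} earns $2$ for $G$, while her other actions earn at most $1$. So $\tau=1$, and in the same way $\tau'=1$. This determines the whole profile.

\subsubsection{Part (b)}

Put $\rho=8\cdot960\cdot5^4\,\eps$, and choose $\eps_0$ so that $\rho\le\delta/24$ whenever $\eps\le\eps_0$. An $\eps$-Nash equilibrium of $\Gamma^*$ is a $4\eps$-Nash equilibrium of $B(\Pi/2)$. Proposition~\ref{prop:sim}(b), with $k=5$, turns it into a $\rho$-Nash equilibrium of $\Pi$. We distinguish two cases.

\medskip\noindent\textbf{Case 1: $\alpha'\ge1/6$.}
By $(\ast)$, no action of $A'$ earns more than $\delta/4+6\rho\le\delta/2$. Applied to the bets, this says that $\bar x$ is within $\delta/2$ of the uniform distribution on $Q$. In particular $x(\bot)\le\delta/2$. Applied to \emph{Follow}, it gives $\alpha\ge1/2$. By $(\ast)$ again, no bet of $A$ earns more than $\delta/4+2\rho\le \delta$, so $\bar y$ is within $\delta$ of uniform.

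Let $x^\circ$ be $x$ conditioned on $X$. Its distance from $x$ is $x(\bot)$, so its marginal on $Q$ is within $\delta$ of uniform. Since $x(X)\ge1/2$, $(\ast)$ shows that $x^\circ$ earns at least the payoff of $\bot$ minus $2\rho$. The seeker's term in the payoff of $T$ is never positive, so
\[
\mathbb E_{x^\circ\otimes y}W\ \ge\ 1-\delta/2-2\rho\ \ge\ 1-\delta .
\]
Proposition~\ref{prop:test}(b) now gives an input accepted by $\Phi$.

\medskip\noindent\textbf{Case 2: $\alpha'<1/6$.}
Then \emph{Exit} earns less than $-1/2$ for $G$, and her other actions earn at least $0$. Hence $\tau\le2\rho\le1/12$. So \emph{Exit} also earns less than $-1/2$ for $G'$, and $\tau'\le1/12$.

Let $g$ and $g'$ be the strategies of $G$ and $G'$ conditioned on not exiting. An action of $\Gamma$ earns for $G$ exactly $1-\tau'$ times its payoff against $g'$ in $\Gamma$, and symmetrically for $G'$. By $(\ast)$, both regrets at $(g,g')$ in $\Gamma$ are at most
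\[
\frac{\rho}{(1-\tau)(1-\tau')}\le2\rho .
\]
This proves part (b) with $c_0=16\cdot 960\cdot 5^4$. \qed

\subsection{Proof of the Technical Results}\label{sec:technical}

\begin{proof}[Proof of Proposition~\ref{prop:sim}]
Let $\eta=1/(48k^2)$. The actions of each player are divided into $2k$ blocks, indexed by $U\cup V$. For the row player, block $u\in U$ consists of the pairs $(u,a)$ with $a$ an action of $u$, and block $v\in V$ consists of a single action. For the column player, block $v\in V$ consists of the pairs $(v,b)$, and block $u\in U$ consists of a single action.

If the players choose blocks with the same index, the row player pays $1$ to the column player. If they choose $(u,a)$ and $(v,b)$, they get $\eta M^{uv}(a,b)$ and $\eta M^{vu}(b,a)$, respectively. In all other cases they get $0$.

Take an $\eps$-Nash equilibrium with $0\le\eps\le\eta$. Let $\xi_w$ and $\zeta_w$ be the probabilities that the row and column players give to block $w$. The payoffs that come from $\Pi$ have absolute value at most $\eta$, so
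\[
\max_w\xi_w-\langle\xi,\zeta\rangle\le3\eta
\qquad\text{and}\qquad
\langle\xi,\zeta\rangle-\min_w\zeta_w\le3\eta .
\]
Since $\max_w\xi_w\ge\frac1{2k}\ge\min_w\zeta_w$, adding these inequalities gives $\xi_w\le\frac1{2k}+6\eta$ and $\zeta_w\ge\frac1{2k}-6\eta$ for every $w$. The $\xi_w$ sum to $1$, so also $\xi_w\ge\frac1{2k}-12k\eta$. Thus every block of either player has probability at least $\frac1{4k}$.

Let $x_u$ be the row strategy conditioned on block $u\in U$, and let $y_v$ be the column strategy conditioned on block $v\in V$. By $(\ast)$, a player's strategy conditioned on any block earns within $4k\eps$ of her best reply. The row player's single action in block $v$ earns $-\zeta_v$. Hence all $\zeta_v$ with $v\in V$ are within $4k\eps$ of $\mu:=\min_{v\in V}\zeta_v$. Her action $(u,a)$ earns
\[
-\zeta_u+\eta\sum_{v\in V}\zeta_v\,(M^{uv}y_v)_a ,
\]
which is within $4k^2\eta\eps$ of $-\zeta_u+\eta\mu\,\pi_u(a,y)$. So the regret of $u$ at $(x,y)$ in $\Pi$ is at most
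\[
\frac{4k\eps+8k^2\eta\eps}{\eta\mu}\ \le\ 5k\eps\cdot48k^2\cdot4k\ =\ 960k^4\eps .
\]
The column player's single action in block $u$ earns $\xi_u$, and the same calculation bounds the regrets of the column agents. This proves (b).

For (a), take $\eps=0$. Then $(x,y)$ is the unique equilibrium of $\Pi$. Moreover $\zeta_v=\mu$ for all $v\in V$, and the $\xi_u$ with $u\in U$ have a common value $\lambda>0$. Let $p_w$ be the equilibrium payoff of agent $w$ in $\Pi$. Each player is indifferent between all her blocks, which gives
\[
\zeta_u=\mu(1+\eta p_u)\quad(u\in U),\qquad \xi_v=\lambda(1-\eta p_v)\quad(v\in V).
\]
Since $\zeta$ and $\xi$ sum to $1$, these equations determine $\mu$ and $\lambda$, and hence the whole profile. So $B(\Pi)$ has at most one equilibrium, and by Nash's theorem it has exactly one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:display}]
By Fact~\ref{fact:ggh}, we can construct a bimatrix game $H$ with a unique equilibrium, from which $s$ can be computed in polynomial time. Every bimatrix game has a rational equilibrium of polynomial length. So we can compute a number $\ell=\mathrm{poly}(|I|)$ such that all probabilities in the equilibrium of $H$ have denominator at most $2^\ell$.

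We build a polymatrix game whose first two agents play $H$ and receive nothing else. Each later agent has actions $0$ and $1$. Action $0$ earns $0$, and the payoff of action $1$ depends only on earlier agents. We will ensure that this payoff is nonzero when the earlier agents are in equilibrium. By induction the game then has a unique equilibrium, in which all later agents play pure strategies.

We first extract the binary digits of the equilibrium of $H$. Let $z$ be the probability of some action of $H$, and put
\[
q=2\ell+3,\qquad \theta=z/2+2^{-(q+\ell+2)}\in(0,1).
\]
In equilibrium $2^{q-1}z$ is either an integer or at distance at least $2^{-\ell}$ from every integer. Hence $2^q\theta$ is not an integer. Add $q$ agents, and let $\beta_t$ be the probability that the $t$-th of them plays $1$. Her payoff for playing $1$ is
\[
\theta-\sum_{t'<t}2^{-t'}\beta_{t'}-2^{-t}.
\]
By induction on $t$, this payoff is nonzero in equilibrium and $\beta_t$ is the $t$-th binary digit of $\theta$. So $2\sum_t 2^{-t}\beta_t$ is within $2^{-2\ell-2}$ of $z$. Distinct fractions with denominators at most $2^\ell$ differ by at least $2^{-2\ell}$, and $z$ can be recovered from the digits in polynomial time using continued fractions.

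We add such agents for every action of $H$. We can then construct a circuit of NAND gates, of size $\mathrm{poly}(|I|,|E|)$, that takes all the digits and computes in turn the equilibrium of $H$, the solution $s$, and the bits $E_t(s)$. For each gate we add an agent whose action $1$ earns $\frac32-\beta-\beta'$, where $\beta$ and $\beta'$ are the probabilities with which the agents of its inputs play $1$.

To make the game bipartite, we put the digit agents of each player of $H$ on the side opposite to that player. Whenever an agent needs to read a bit $\beta$ from her own side, she reads a copy of it, made by a new agent on the other side whose action $1$ earns $\beta-\frac12$. Using further copies, we arrange that each output $E_t(s)$ is played by a separate row agent $o_t$.

Finally, we equalize the two sides by adding agents with a single action, and divide all entries by a common positive number so that they lie in $[-1,1]$. The equilibrium remains unique. Proposition~\ref{prop:sim}(a) gives the required game, with $e_t=(o_t,1)$.
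\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Apply Fact~\ref{fact:pcp} to $\Phi$, and put $h=\lceil\sqrt L\,\rceil$ and $\delta=\gamma/(48d)$. There are at most $2L$ variables. Split them into $h$ groups of at most $2h$ variables, and let $Q'$ index the groups.

Say that a constraint \emph{touches} a group if it involves one of the group's variables. A group is touched by at most $2dh$ constraints, so each constraint shares a group with fewer than $4dh$ others. By greedy coloring, we can split the constraints into $4dh$ classes (some possibly empty) so that no two constraints of one class touch the same group. Let $Q$ index the classes. Each class has at most $h$ constraints.

An answer to $i\in Q$ is an assignment to the variables of the constraints in class $i$ that satisfies these constraints. Such an answer exists because $\Phi$ is satisfiable. An answer to $j\in Q'$ is any assignment to group $j$. We set $W=1$ if the two answers agree on their common variables, and $W=0$ otherwise. Each question has at most $|\Sigma|^{2h}$ answers, which gives the time bound.

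For (a), let $a^*_i$ and $b^*_j$ be the restrictions of the assignment given by Fact~\ref{fact:pcp}(a). These always agree. An answer $a\ne a^*_i$ differs from that assignment on some variable, and so it disagrees with $b^*_j$ for the group $j$ of that variable.

For (b), replace both marginals by uniform ones, and keep the conditional distributions of the answers (choosing arbitrary answers for questions of probability $0$). Then $\mathbb E W\ge1-3\delta$. Next, replace the answer to each $i$ by a fixed answer $a_i$ that maximizes $\mathbb E W$, and then do the same for each $j$, obtaining answers $b_j$. Neither step decreases $\mathbb E W$. So the number of pairs $(i,j)$ for which $a_i$ and $b_j$ disagree is at most
\[
3\delta\cdot4dh^2\le48d\delta L=\gamma L .
\]
Together, the $b_j$ form an assignment to all variables. Suppose that it violates a constraint of class $i$. Since $a_i$ satisfies this constraint, $a_i$ disagrees with $b_j$ for some group $j$ that the constraint touches. No other constraint of class $i$ touches group $j$. So distinct violated constraints give distinct disagreeing pairs, and at most $\gamma L$ constraints are violated. Fact~\ref{fact:pcp}(b) completes the proof.
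\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Let $\eps=\min\{\eps_0,\eps_R/c_0\}$, and let $I$ be an instance of \UEOL{} of size $n$. Let $\Gamma$ be the game that Fact~\ref{fact:rub} gives for $I$. Let $\Phi$ be the circuit of size $O(n)$ that accepts exactly the solutions of $I$, and let $D$ be the identity.

Theorem~\ref{thm:embed} constructs, in time $2^{n^{1/2+o(1)}}$, a normalized game $\Gamma^*$ with a unique equilibrium. An $\eps$-Nash equilibrium of $\Gamma^*$ gives either an input accepted by $\Phi$ or an $\eps_R$-Nash equilibrium of $\Gamma$. The former is the solution of $I$, and the latter yields that solution by Fact~\ref{fact:rub}. This proves part (a).

For part (b), we may assume $c<1$. The size $N$ of $\Gamma^*$ satisfies $\log N\le n^{1/2+o(1)}$. An algorithm with running time $N^{O(\log^{1-c}N)}=2^{O(\log^{2-c}N)}$ would therefore solve $I$ in time $2^{n^{1-c/2+o(1)}}$, contradicting Hypothesis~\ref{hyp}. \qed

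\section{Proof of Theorem~\ref{thm:unique}}\label{sec:unique}

The construction is a form of Bennett's method of running a computation, copying its output, and running it backwards~\cite{Ben}.

Fix a promised instance of the problem, and let $w^*$ be its unique solution. By assumption, we can construct an \EOL{} instance and a polynomial-time map $g$ that sends each of its solutions to a solution of our instance, and hence to $w^*$. The graph of the \EOL{} instance is a disjoint union of paths with at least one edge, cycles, and isolated vertices. Call the first vertex of such a path a \emph{source} and the last a \emph{sink}. Every sink is a solution, and so is every source other than $0$.

The vertex $0$ has no incoming edge. If it has no outgoing edge, then it is a solution, so $w^*=g(0)$ and the reduction is trivial. Assume then that $0$ is a source.

Call a string $w$ \emph{valid} if it solves our instance. Validity can be tested in polynomial time, and only $w^*$ is valid. The new graph has a vertex $(v,\bullet)$ for each old vertex $v$, and a vertex $(v,w)$ for each old vertex $v$ and each string $w$ within the length bound for solutions. Its edges are the following:
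\begin{itemize}
\item $(u,\bullet)\to(v,\bullet)$ for each old edge $u\to v$;
\item $(v,w)\to(u,w)$ for each old edge $u\to v$ and valid $w$;
\item $(v,\bullet)\to(v,w)$ for each sink $v$ and valid $w$;
\item $(v,w)\to(v,\bullet)$ for each source $v\ne0$ and valid $w$.
\end{itemize}

Since only one string is valid, each vertex has at most one successor and at most one predecessor. Both can be found in polynomial time. Indeed, the only cases in which we must produce the valid string, rather than test a given one, are the successor of $(v,\bullet)$ for a sink $v$ and the predecessor of $(v,\bullet)$ for a source $v\ne0$. In both cases the string is $g(v)$.

Each old cycle gives two cycles. Each old path that does not start at $0$ gives one cycle, which runs along the path with label $\bullet$ and returns with label $w^*$. The path that starts at $0$ gives a path from $(0,\bullet)$ to $(0,w^*)$. All other vertices are isolated.

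Encode the vertices by strings of a fixed length, with $(0,\bullet)$ as the zero string, and treat unused strings as isolated vertices. Let the successor and predecessor circuits return their input when the corresponding edge does not exist. The resulting \EOL{} instance has the single solution $(0,w^*)$, from which we read $w^*$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:fixp}]
Etessami and Yannakakis~\cite{EY} showed that such a circuit has a rational fixed point of polynomial length, and that finding one reduces to \EOL. Require all coordinates of a solution to be written in lowest terms, in a canonical encoding. Solutions can then be verified in polynomial time, and under the promise there is exactly one. So the problem is in UPPAD by Theorem~\ref{thm:unique}.

For hardness, \cite[Theorem 3.1]{GGH} reduces \EOL{} to solving a system of equations
\[
x_w=\min\{1,\max\{0,\ a x_u+b x_v+c\}\},
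\]
with one equation for each variable $x_w$, so that the exact solutions of the system are in bijection with the solutions of the instance. These are the fixed points of the linear arithmetic circuit that computes the right-hand sides.
\end{proof}

Theorem~\ref{thm:unique} also shows that Theorem~\ref{thm:lower} does not depend on the particular form of \UEOL. Consider any problem with unique solutions for which, given an instance of size $n$, we can construct in polynomial time a verifying circuit of size $n^{1+o(1)}$ and a reduction to an \EOL{} instance of size $n^{1+o(1)}$. Apply Theorem~\ref{thm:embed} with the verifying circuit as $\Phi$, the game of Fact~\ref{fact:rub} as $\Gamma$, and the instance and solution map of Theorem~\ref{thm:unique} as $I$ and $D$. The argument of Section~\ref{sec:lower} then proves Theorem~\ref{thm:lower}(a) for this problem as well.

\section{Conclusion and Open Problems}\label{sec:conclusion}

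Under Hypothesis~\ref{hyp}, the promise of a unique equilibrium does not substantially reduce the time needed to find an $\eps$-Nash equilibrium of a bimatrix game, for a small constant $\eps$. Moreover, \UEOL{} captures all problems with unique solutions that reduce to \EOL. We close with three questions.

\begin{itemize}
\item \textbf{Is hardness of End-of-Line enough?} Theorem~\ref{thm:embed} accepts an arbitrary game $\Gamma$, and uniqueness is required only of $I$. Proving Theorem~\ref{thm:lower}(b) from Rubinstein's hypothesis alone would show, by Fact~\ref{fact:ggh}, that this hypothesis makes UPPAD hard. We do not know whether it does.

\item \textbf{Stable games.} Our construction controls only the exact equilibria of $\Gamma^*$, and its approximate equilibria may be far from each other. Does the lower bound hold for the approximation-stable games of~\cite{ABBSV}, in which all approximate equilibria are close to a single equilibrium?

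\item \textbf{The value of $\eps$.} Our reduction loses a large constant factor in the error. Is the smallest error achievable in polynomial time the same with and without the promise of uniqueness?
\end{itemize}

\end{document}
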